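\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\curl}{\operatorname{curl}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Global wellposedness of Maxwell--Pauli equations]{Global wellposedness of the many-body Maxwell--Pauli equations in the full space and with perfectly conducting boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
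\subjclass[2020]{35Q40, 35Q61, 35L50}
\keywords{Maxwell--Pauli equations, Maxwell--Schr\"odinger equations, perfectly conducting boundary conditions, a priori estimates, stability of matter}

\begin{document}
\begin{abstract}
We consider $n$ nonrelativistic electrons with spin coupled to their self-generated classical electromagnetic field, either in $\R^3$ or in a smooth domain with perfectly conducting walls. If the system is energetically stable, we show that regular data of any size give rise to a unique global strong solution. The result covers atoms and molecules with the physical values of the constants, as well as anisotropic media. We estimate time derivatives and recover the space derivatives from the equations and the divergence conditions. The estimates close because the field is slow compared to the wave function, which allows us to use the Stein--Tomas theorem on small cubes.
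\end{abstract}
\maketitle

\section{Introduction and main result}

The Maxwell--Pauli equations govern nonrelativistic electrons with spin and the classical electromagnetic field generated by them. They are the evolution equations behind the theory of stability of matter in magnetic fields~\cite{Fe,FLL,LLS}. For one particle without spin in $\R^3$ they reduce to the Maxwell--Schr\"odinger system, for which one has global weak solutions~\cite{GNS}, global strong solutions~\cite{NW}, and wellposedness in the energy space~\cite{BT}. For several particles without spin there is a local result~\cite{Pe}. In the presence of spin, Kieffer~\cite{Ki} constructed global weak solutions under the assumption of energetic stability. To our knowledge, global existence and uniqueness of strong solutions has remained open as soon as there is spin, or more than one particle, or a boundary. We settle these three cases simultaneously.

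Let $G\subseteq\R^3$ be a domain with compact smooth boundary and outer unit normal $\nu$, where $G=\R^3$ is allowed. The permittivity and permeability $\eps,\mu\in C^\infty(\overline G)^{3\times3}$ are real, symmetric, positive definite, and equal to the identity outside a bounded set. The wave function $\psi(t,x_1,\dots,x_n)$ takes values in $(\mathbb C^2)^{\otimes n}$. We write $p_k=-i\nabla_{x_k}$ and $\sigma_k$ for the vector of Pauli matrices acting on the $k$-th spin. Given $q,g\in\R$, a potential $V\colon G^n\to\R$, and a vector potential $A$, the Hamiltonian is
\[
 H(A)=\sum_{k=1}^n\Big((p_k-qA(x_k))^2-gq\,\sigma_k\cdot\curl A(x_k)\Big)+V .
\]
The Pauli operator corresponds to $g=1$ and the Schr\"odinger operator to $g=0$. In the Coulomb gauge the equations read
\begin{equation}\label{MP}
\begin{aligned}
 i\partial_t\psi&=H(A)\psi+\Phi(\psi)\psi &&\text{in } G^n,\\
 \partial_tA&=-E,\quad \partial_tE=\eps^{-1}\curl(\mu^{-1}B)-\PP\eps^{-1}J &&\text{in } G,\\
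 B&=\curl A,\quad \div(\eps A)=0 &&\text{in } G,\\
 \psi&=0\ \text{ on }\partial(G^n),\qquad A\times\nu=0 &&\text{on }\partial G,\\
 (\psi,A,E)(0)&=(\psi_0,A_0,E_0).
\end{aligned}
\end{equation}
In particular, the conditions $E\times\nu=0$ and $B\cdot\nu=0$ of a perfect conductor hold. Here $\PP$ is the projection onto the fields $a$ with $\div(\eps a)=0$ which is orthogonal for $(a,b)_\eps=\int_G\eps a\cdot b\,dx$.

To define $J$ and $\Phi$, let $\langle u,v\rangle_k(x)$ be the inner product of $u$ and $v$ with respect to the spins and all variables other than $x_k=x$. We put
\begin{gather*}
 \rho(u,v)=\sum_k\langle u,v\rangle_k,\qquad
 \phi(u,v)=\int_G\Gamma(\cdot,y)\rho(u,v)(y)\,dy,\\
 j(u,v)=\sum_k\big(\langle p_ku,v\rangle_k+\langle u,p_kv\rangle_k+g\curl\langle\sigma_ku,v\rangle_k\big),
\end{gather*}
where $\Gamma$ is the Dirichlet Green function of $-\div\eps\nabla$ on $G$. With a constant $\kappa\ge0$, we then set
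\[
 J=q\,j(\psi,\psi)-2q^2\rho(\psi,\psi)A,\qquad \Phi(\psi)=\kappa\sum_k\phi(\psi,\psi)(x_k).
\]
For $\kappa=0$ and the Coulomb potential $V$ of electrons and fixed nuclei, \eqref{MP} is the many-body system of~\cite{Ki}. For $n=1$ and $\kappa=q^2$ it is the usual self-consistent one-body system, with total electric field $E-q\nabla\phi(\psi,\psi)$.

A related work is the regularity theory of Spitz~\cite{Sp} for linear Maxwell equations. A perfectly conducting wall is a characteristic boundary. In~\cite{Sp} only those derivatives which preserve the boundary condition are treated by energy estimates. The remaining ones are read off from the system and from the divergence conditions. Our treatment of the coupled problem is similar in this respect. We differentiate in time, and we also carry out the Littlewood--Paley decomposition in time only. The boundary conditions are thus never disturbed, and space regularity of the fields is recovered afterwards from Lemma~\ref{LemDivCurl}.

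In this way one is led to the term $\int E\cdot j(\psi,\partial_t\psi)\,dx$ in the derivative of $\|\partial_t\psi\|^2_{L^2}$, where the energy only bounds $E$ in $L^2$. If $\psi$ has space frequency $N$, Sobolev's inequality gives the useless growth rate $N^{1/2}$. In~\cite{NW} this loss is overcome by Strichartz estimates for both equations. Near a boundary the available Strichartz estimates are weaker, see~\cite{BSS,BS}. Moreover, the spin current is divergence free and so is not improved by the projection $\PP$.

We use instead that the field is slow. The part of $E$ with time frequency above $N^{3/2}$ is smaller by a factor $N^{-1/2}$. The remaining part only couples components of $\psi$ whose time frequencies differ by at most $N^{3/2}$. Each such component is a quasimode of the Dirichlet Laplacian with relative error $N^{3/2}$. This is exactly the size of the magnetic terms, and also of the error caused by flattening the boundary on cubes of side $N^{-1/2}$. On these cubes the Stein--Tomas theorem gains the missing factor $N^{-1/2}$. No dispersive property of the field is needed.

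Localization to frequency dependent cubes and reflection are known from spectral cluster estimates~\cite{SS}. The related use of short time intervals goes back to~\cite{BGT,KT} and also underlies~\cite{NW}.

We now introduce the function spaces. Let $\cH^0=L^2(G^n,(\mathbb C^2)^{\otimes n})$. If $V$ is symmetric, $\cH^0$ may also be taken to be the antisymmetric subspace, which is invariant under all operators in~\eqref{MP}. Let $H_0=1-\sum_k\Delta_{x_k}$ with Dirichlet conditions. We set $\cH^s=D(H_0^{s/2})$ with norm $\|u\|_s=\|H_0^{s/2}u\|_{L^2}$. For the real vector fields we use
\begin{gather*}
 \cV_0=\{a\in L^2(G)^3\colon\div(\eps a)=0\},\\
 \cV=\{a\in\cV_0\colon\curl a\in L^2(G)^3,\ a\times\nu=0\},
\end{gather*}
with $\|a\|_\eps^2=(a,a)_\eps$ and $\|a\|_\cV^2=\|a\|^2_\eps+(\mu^{-1}\curl a,\curl a)$. The form $(\mu^{-1}\curl a,\curl a)$ on $\cV$ defines the selfadjoint operator $\cC=\eps^{-1}\curl\mu^{-1}\curl$ in $\cV_0$. On the real Hilbert space $X=\cH^1\times\cV\times\cV_0$ the energy of $z=(\psi,A,E)$ is
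\[
 \cE(z)=\langle H(A)\psi,\psi\rangle+\frac\kappa2\int_G\phi(\psi,\psi)\rho(\psi,\psi)\,dx+\frac12\|E\|_\eps^2+\frac12(\mu^{-1}B,B).
\]
We assume that there are constants $C_V,C_S\ge0$ and $\theta\in[0,1)$ with
\begin{align}
 &\|Vu\|_{L^2}\le C_V\|u\|_{H^1} &&\text{for } u\in H^1_0(G^n),\tag{V}\label{V}\\
 &\langle H(A)\psi,\psi\rangle+\tfrac\theta2(\mu^{-1}B,B)\ge-C_S &&\text{for } A\in\cV,\ \psi\in\cH^1,\ \|\psi\|_0=1.\tag{S}\label{S}
\end{align}
The second condition expresses energetic stability.

\begin{theorem}\label{Main}
Assume~\eqref{V} and~\eqref{S}. Let $r>0$. Take $\psi_0\in\cH^2$ with $\|\psi_0\|_0=1$, $A_0\in D(\cC)$, and $E_0\in\cV$ such that $H(A_0)\psi_0\in\cH^1$ and
\begin{equation}\label{Data}
 \|\psi_0\|_2+\|H(A_0)\psi_0\|_1+\|A_0\|_\cV+\|\cC A_0\|_\eps+\|E_0\|_\cV\le r .
\end{equation}
Then~\eqref{MP} has a unique solution $z=(\psi,A,E)$ on $[0,\infty)$ which belongs to $W^{1,\infty}((0,T),X)$ for all $T>0$. It conserves $\|\psi\|_0$ and $\cE$. For each $T>0$ there is a constant $C=C(r,T)$ with
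\[
 \|\psi(t)\|_2+\|(A,E,B)(t)\|_{H^1(G)}+\|\partial_tz(t)\|_X\le C
\]
for almost all $t\in[0,T]$. Two solutions whose data obey~\eqref{Data} satisfy
\[
 \|z(t)-\tilde z(t)\|_X\le C\|z(0)-\tilde z(0)\|_X\qquad\text{for } t\in[0,T].
\]
\end{theorem}

We comment on the assumptions and on the scope of the theorem.

\begin{rem}
\begin{enumerate}
\item By Hardy's inequalities, \eqref{V} holds for Coulomb potentials of electrons and fixed nuclei. It also holds for image charge potentials bounded by $C\sum_k\operatorname{dist}(x_k,\partial G)^{-1}$.

\item For $0\le g\le1$ we have $H(A)\ge(1-g)\sum_k(p_k-qA(x_k))^2+V$. Hence \eqref{S} follows from~\eqref{V} and the diamagnetic inequality if $0\le g<1$. It also holds if $g=1$ and $V$ is bounded from below. In these cases the theorem is unconditional.

\item Let $g=1$, $G=\R^3$, $\eps=\mu=I$, $q^2=4\pi\alpha$, and let $V$ be $\alpha$ times the Coulomb potential of the electrons and of nuclei of charge at most $Z$. Lieb, Loss, and Solovej~\cite{LLS} showed that on the antisymmetric subspace the left-hand side of~\eqref{S} with $\theta=1$ is bounded from below if $Z\alpha^2\le0.041$ and $\alpha\le0.06$. If these inequalities are strict, one rescales and applies their result with a slightly larger $\alpha$ to obtain~\eqref{S}. For the physical value $\alpha\approx1/137$ this covers all $Z\le700$. For large $Z\alpha^2$ the energy is unbounded from below~\cite{FLL,LY}, and we make no claim.

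\item The conditions on the data say that $\partial_tz(0)$, computed from~\eqref{MP}, belongs to $X$. They play the role of the compatibility conditions in~\cite{Sp}. We do not prove uniqueness for data which merely have finite energy. For $n=1$, $g=0$, and $G=\R^3$ in vacuum, the papers~\cite{BT,NW} allow rougher data than we do.
\end{enumerate}
\end{rem}

In Section~\ref{Sec2} we collect the stationary estimates, including the localized $L^4$-estimate. Section~\ref{Sec3} contains the a priori estimates for a spectrally truncated system. Its central step is the space-time estimate in Proposition~\ref{PropTime}. In Section~\ref{Sec4} we remove the truncation and prove uniqueness.

\textbf{Notation:} The inner product $\langle\cdot,\cdot\rangle$ of $\cH^0$ is linear in the first argument, and $(\cdot,\cdot)$ is that of $L^2(G)^3$. All constants may depend on $G,\eps,\mu,n,q,g,\kappa$ and the constants in~\eqref{V} and~\eqref{S}. We abbreviate
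\[
 \|u\|_*=\|u\|_1^{1/2}\|u\|_2^{1/2},
\]
so that $\|u\|_1\le\|u\|_*\le\|u\|_0^{1/4}\|u\|_2^{3/4}\le\|u\|_2$.

\section{Function spaces, energy, and localization}\label{Sec2}

We first record how the divergence condition supplies the missing normal derivative. The next lemma is classical, see~\cite{We}. It is the stationary form of the mechanism in Proposition~3.3 of~\cite{Sp}.

\begin{lem}\label{LemDivCurl}
Let $\beta\in\{\eps,\mu\}$ and let $a$, $\curl a$, and $\div(\beta a)$ be square integrable on $G$. Assume that $a\times\nu=0$ or $(\beta a)\cdot\nu=0$ on $\partial G$. Then
\[
 \|a\|_{H^1}\le C\big(\|a\|_{L^2}+\|\curl a\|_{L^2}+\|\div(\beta a)\|_{L^2}\big).
\]
\end{lem}

\begin{proof}
We recall the argument for $a\times\nu=0$, the case used in the a priori estimates. Where $\beta=I$ and far from $\partial G$, one uses the Fourier transform. For the other pieces of a partition of unity we pull $a$ back as a one-form. We may thus assume that $G=\R^3_+$ and that $a$ has compact support, with a new smooth and uniformly positive matrix $\beta$.

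Extend $a_1,a_2$ oddly and $a_3$ evenly. The extension has its curl in $L^2(\R^3)$, and hence $a=b+\nabla w$ with $b\in H^1(\R^3)^3$ and an odd function $w$. On $\R^3_+$ the function $w$ solves the Dirichlet problem $\div(\beta\nabla w)=\div(\beta a)-\div(\beta b)\in L^2$. Tangential difference quotients then bound $\partial_1a$ and $\partial_2a$ in $L^2$. The identities
\begin{gather*}
 \partial_3a_1=(\curl a)_2+\partial_1a_3,\qquad \partial_3a_2=\partial_2a_3-(\curl a)_1,\\
 \beta_{33}\partial_3a_3=\div(\beta a)-\sum_{(l,m)\ne(3,3)}\beta_{lm}\partial_la_m-\sum_{l,m}(\partial_l\beta_{lm})a_m
\end{gather*}
and the positivity of $\beta_{33}$ yield the normal derivatives.
\end{proof}

In particular, $\|\cdot\|_\cV$ is equivalent to the $H^1$-norm on $\cV$. The kernel of $\PP$ is the closure of $\nabla C_c^\infty(G)$, whose elements have zero curl and zero tangential trace. Therefore,
\begin{equation}\label{Proj}
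 \PP h\in\cV,\quad\curl\PP h=\curl h,\quad\|\PP h\|_\cV\le C\|h\|_{H^1}\qquad\text{for } h\in H^1_0(G)^3.
\end{equation}

We write $H(A)=H_0-1+V-qM_1(A)+q^2M_2(A,A)$ with the symmetric operators
\begin{gather*}
 M_1(a)=\sum_k\big(2a\cdot p_k-i\div a+g\,\sigma_k\cdot\curl a\big)(x_k),\\
 M_2(a,b)=\sum_k(a\cdot b)(x_k).
\end{gather*}
Integration by parts gives
\[
 \langle M_1(a)u,v\rangle=\int_Ga\cdot j(u,v)\,dx,\qquad\langle M_2(a,b)u,v\rangle=\int_Ga\cdot b\,\rho(u,v)\,dx .
\]

\begin{lem}\label{LemProd}
Let $a,b\in H^1(G)^3$ and $u,v\in\cH^2$. Then $j(u,v)$ and $\rho(u,v)$ belong to $H^1_0(G)$, and
\begin{gather}
 \|M_1(a)u\|_0\le C\|a\|_{H^1}\|u\|_*,\qquad\|M_2(a,b)u\|_0\le C\|a\|_{H^1}\|b\|_{H^1}\|u\|_1,\label{P1}\\
 |\langle M_1(a)u,v\rangle|\le C\|a\|_{H^1}\|u\|_1\|v\|_0^{1/2}\|v\|_1^{1/2},\label{P2}\\
 \|j(u,v)\|_{L^{3/2}}+\|\rho(u,v)\|_{L^2}\le C\|u\|_1\|v\|_1,\label{P3}\\
 \|j(u,v)\|_{H^1}+\|\rho(u,v)\|_{H^2}\le C\big(\|u\|_*\|v\|_2+\|u\|_2\|v\|_*\big),\label{P4}\\
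 \|\phi(u,v)\|_{L^\infty}\le C\|u\|_1\|v\|_0,\qquad\|\Phi(u)u\|_1\le C\|u\|_1^2\|u\|_2.\label{P5}
\end{gather}
\end{lem}

\begin{proof}
Fix $k$ and view $u$ as a function of $x_k\in G$ with values in the Hilbert space of the other variables and the spins. The Dirichlet Laplacians $-\Delta_{x_l}$ are nonnegative and commute, so that $\|\Delta_{x_k}u\|_0\le\|u\|_2$. Elliptic regularity and the inequalities of Sobolev and Agmon hold for Hilbert space valued functions. With all norms taken in $x_k$, they give
\begin{gather*}
 \|u\|_{L^3}\le C\|u\|_0^{1/2}\|u\|_1^{1/2},\qquad\|u\|_{L^6}\le C\|u\|_1,\\
 \|u\|_{L^\infty}+\|\nabla u\|_{L^3}\le C\|u\|_*,\qquad\|\nabla u\|_{L^6}+\|\nabla^2u\|_{L^2}\le C\|u\|_2 .
\end{gather*}
Now \eqref{P1} to \eqref{P4} follow from H\"older's inequality. Each term of $j$ and $\rho$ contains an undifferentiated factor and thus has trace zero.

We have $0\le\Gamma(x,y)\le C|x-y|^{-1}$ with $C$ depending only on the ellipticity bounds of $\eps$, see~\cite{GW}. (For unbounded $G$ one uses an exhaustion.) The first part of~\eqref{P5} hence follows from Hardy's inequality. For the second part we also use the bound on $\|u\|_{L^\infty}$ and $\|\nabla\phi(u,u)\|_{L^2}^2\le C\int\phi(u,u)\rho(u,u)\,dx\le C\|u\|_1^4$.
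\end{proof}

For $\eta=(\eta_1,\eta_2,\eta_3)\in X$ we introduce the seminorm $|\eta|^2=\|\eta_1\|_0^2+\|\eta_2\|_\eps^2$.

\begin{lem}\label{LemEnergy}
The energy $\cE$ is a continuous polynomial on $X$. If $\|z\|_X\le K$, there is a constant $C=C(K)$ such that
\begin{align}
 \langle H(A)u,u\rangle&\ge\tfrac12\|u\|_1^2-C\|u\|_0^2,\label{E1}\\
 \cE''(z)(\eta,\eta)&\ge\tfrac12\|\eta\|_X^2-C|\eta|^2,\label{E2}\\
 |\cE'''(z)(\eta,\eta,\eta)|&\le C\big(\|\eta_1\|_0+\|\eta_2\|_\cV\big)\|\eta\|_X^2\label{E3}
\end{align}
for all $u\in\cH^1$ and $\eta\in X$.
\end{lem}

\begin{proof}
Besides $\|\psi\|_1^2+\frac12(\mu^{-1}B,B)+\frac12\|E\|_\eps^2$, the energy contains the four terms stemming from $V-1$, $M_1$, $M_2$, and $\Phi$. By~\eqref{V} and Lemma~\ref{LemProd}, the corresponding multilinear forms are bounded on $X$. They remain bounded if one freely chosen wave function $v$ among their arguments is measured by $\|v\|_0^{1/2}\|v\|_1^{1/2}$. Young's inequality now gives~\eqref{E1}.

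It also gives~\eqref{E2}, since the only contribution of the four terms to $\cE''$ without a factor $\eta_1$ is $2q^2\int|\eta_2|^2\rho(\psi,\psi)\,dx\ge0$. Finally, each term of $\cE'''$ contains a factor $\eta_2$, except for those stemming from $\Phi$. These are bounded by $C\|\psi\|_1\|\eta_1\|_0^3$ due to~\eqref{P5} and the symmetry of $\Gamma$.
\end{proof}

The derivative of the energy is
\[
 \cE'(z)\eta=2\Re\langle(H(A)+\Phi(\psi))\psi,\eta_1\rangle+(\mu^{-1}B,\curl\eta_2)-(J,\eta_2)+(E,\eta_3)_\eps .
\]
With the antisymmetric form $\Omega(z,\eta)=2\Re\langle i\psi,\eta_1\rangle+(E,\eta_2)_\eps-(A,\eta_3)_\eps$, the differential equations in~\eqref{MP} are therefore equivalent to
\begin{equation}\label{Ham}
 \Omega(\partial_tz,\eta)=\cE'(z)\eta\qquad\text{for all }\eta\in X.
\end{equation}
A solution is a Lipschitz curve in $X$ which satisfies~\eqref{Ham} for almost all $t$.

We turn to the estimate for quasimodes. We use the Stein--Tomas theorem, see~\cite{St}, in the form
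\begin{equation}\label{ST}
 \Big\|\int_{|\xi|=s}e^{ix\cdot\xi}f(\xi)\,dS(\xi)\Big\|_{L^4(\R^3)}\le Cs^{1/4}\|f\|_{L^2(\{|\xi|=s\})},\qquad s>0.
\end{equation}

\begin{lem}\label{LemL4}
Let $\omega\ge1$ and $-\infty<\tau\le\omega^{4/3}$. For $f\in H^2(G)\cap H^1_0(G)$ put $[f]=\|f\|_{L^2}+\omega^{-1}\|(\Delta+\tau)f\|_{L^2}$. Then all such $f$ and $h$ satisfy
\[
 \|f\|_{L^4}\big(\|h\|_{L^4}+\|\nabla h\|_{L^4}\big)\le C\omega^{4/3}[f][h],
\]
where $C$ depends only on $G$.
\end{lem}

\begin{proof}
I) Let $\tau\le\omega$. Since $-\Delta\ge0$, we have $\|\Delta f\|_{L^2}\le\|(\Delta+\tau)f\|_{L^2}+\tau_+\|f\|_{L^2}$, and thus $\|f\|_{H^2}\le C\omega[f]$. The Gagliardo--Nirenberg inequality yields $\|f\|_{L^4}\le C\omega^{3/8}[f]$ and $\|\nabla f\|_{L^4}\le C\omega^{7/8}[f]$. This suffices since $5/4\le4/3$.

From now on let $\tau=N^2$ with $N\ge1$ and $N^{3/2}\le\omega\le N^2$. We show
\begin{equation}\label{L4}
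 N\|f\|_{L^4}+\|\nabla f\|_{L^4}\le CN^{3/4}\omega^{1/2}[f].
\end{equation}
The assertion then follows from $N^{1/2}\omega\le\omega^{4/3}$.

II) Let $G=\R^3$. Polar coordinates, \eqref{ST}, and the Cauchy--Schwarz inequality bound the left-hand side of~\eqref{L4} by
\[
 C\Big(\int_0^\infty(N+s)^2s^{1/2}\big(1+\omega^{-1}|s^2-N^2|\big)^{-2}ds\Big)^{1/2}[f].
\]
Since $|s^2-N^2|\ge N|s-N|$, the range $s\le2N$ contributes at most $CN^{3/2}\omega$ to the integral. The range $s\ge2N$ contributes at most $C\omega^2N^{-1/2}\le CN^{3/2}\omega$.

III) For general $G$ set $\ell=\ell_0N/\omega\le\ell_0$, where $\ell_0\in(0,1]$ is small depending on $G$. Take a smooth partition of unity $(\chi_m)$ of $\R^3$ subordinate to cubes $Q_m$ of side $\ell$ with bounded overlap, such that $|\partial^\alpha\chi_m|\le C\ell^{-|\alpha|}$ for $|\alpha|\le2$. If $Q_m\subseteq G$, let $f_m$ be the zero extension of $\chi_mf$.

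If $Q_m$ meets $\partial G$, after a rigid motion we may assume that $0\in Q_m\cap\partial G$ and that $G$ is locally given by $x_3>\gamma(x_1,x_2)$ with $\gamma(0)=0$ and $\nabla\gamma(0)=0$. The $C^2$-norms of these functions $\gamma$ are uniformly bounded. Put $\Psi(y)=(y_1,y_2,y_3+\gamma(y_1,y_2))$ and let $f_m$ be the odd extension of $(\chi_mf)\circ\Psi$ from $\R^3_+$ to $\R^3$. It belongs to $H^2(\R^3)$ because $f$ has trace zero.

On the support of $f_m$ we have $|D\Psi-I|\le C\ell$ and $|D^2\Psi|\le C$. With norms in $L^2(Q_m\cap G)$ on the right, both cases thus lead to
\[
 \|(\Delta+N^2)f_m\|_{L^2(\R^3)}\le C\big(\|(\Delta+N^2)f\|+\ell\|\nabla^2f\|+\ell^{-1}\|\nabla f\|+\ell^{-2}\|f\|\big).
\]
Elliptic regularity on $G$ gives $\|f\|_{H^2}\le CN^2[f]$ and $\|\nabla f\|_{L^2}\le CN[f]$. The bounds on $\omega$ imply $\ell N^2+\ell^{-1}N+\ell^{-2}\le C\omega$. Summing the squares, we infer $\sum_m[f_m]^2\le C[f]^2$.

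By the bounded overlap and $\ell^2(\mathbb N)\subseteq\ell^4(\mathbb N)$, the square of the left-hand side of~\eqref{L4} is at most $C\sum_m(N\|f_m\|_{L^4}+\|\nabla f_m\|_{L^4})^2$. Step~II) now yields~\eqref{L4}.
\end{proof}

The uniformity in $\tau$ allows us to pass to several particles. We set
\[
 \mathfrak b(u,v)=\|j(u,v)\|_{L^2}+\|\rho(u,v)\|_{H^1}.
\]

\begin{cor}\label{CorBil}
Let $\omega\ge1$ and $\tau\le\omega^{4/3}$. Then all $u,v\in\cH^2$ satisfy
\[
 \mathfrak b(u,v)\le C\omega^{4/3}\big(\|u\|_0+\omega^{-1}\|(H_0-\tau)u\|_0\big)\big(\|v\|_0+\omega^{-1}\|(H_0-\tau)v\|_0\big).
\]
\end{cor}

\begin{proof}
We have to estimate finitely many functions $\langle\Sigma\partial_{x_k}^\alpha u,\partial_{x_k}^{\alpha'}v\rangle_k$ in $L^2(G)$, where $|\alpha|+|\alpha'|\le1$ and the constant matrix $\Sigma$ acts on the spins. Write $H_0=-\Delta_{x_k}+H'$. By the spectral theorem, $H'$ is unitarily equivalent to the multiplication by a function $h\ge1$ on a space $L^2(Y,dy)$. Thus $u$ becomes a family $(u_y)_{y\in Y}$ of functions on $G$, and $(H_0-\tau)u$ becomes $-(\Delta+\tau-h(y))u_y$. The inequalities of Minkowski and H\"older bound the norm in question by
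\[
 C\int_Y\|\partial^\alpha u_y\|_{L^4(G)}\|\partial^{\alpha'}v_y\|_{L^4(G)}\,dy .
\]
We apply Lemma~\ref{LemL4} with $\tau-h(y)$ in place of $\tau$ to the spin components, and then the Cauchy--Schwarz inequality in $y$.
\end{proof}

\section{A priori estimates}\label{Sec3}

For $R\ge1$ let $\Pi$ and $Q$ be the spectral projections of $H_0$ and $\cC$ for the interval $[0,R]$. In $X_R=\Pi\cH^0\times Q\cV_0\times Q\cV_0$ we consider the truncated system
\begin{equation}\label{Gal}
 i\partial_t\psi=\Pi(H(A)+\Phi(\psi))\psi,\qquad\partial_tA=-E,\qquad\partial_tE=\cC A-Q\PP\eps^{-1}J .
\end{equation}
It is equivalent to~\eqref{Ham} for all $\eta\in X_R$. By Lemma~\ref{LemProd} it is an ordinary differential equation in $X_R$ with a continuous polynomial right-hand side. Its solutions are smooth in time and conserve $\|\psi\|_0$ and $\cE$. Throughout this section we fix $T,r>0$ and a solution $z$ of~\eqref{Gal} with
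\begin{equation}\label{GalData}
 \|\psi(0)\|_0=1,\qquad\|z(0)\|_X+\|\partial_tz(0)\|_X\le r .
\end{equation}
Constants may depend on $r$ and $T$, but never on $R$.

By~\eqref{S}, the energy bounds $E$ and $B$ in $L^2$, and hence $\|A(t)\|_\cV\le C(1+|t|)$. Estimate~\eqref{E1} then bounds $\|\psi(t)\|_1$ on bounded intervals. So $z$ exists on $\R$ and
\begin{equation}\label{EnBd}
 \|z(t)\|_X\le C\qquad\text{for } t\in[-1,T+1].
\end{equation}
We write the first equation in~\eqref{Gal} as $i\partial_t\psi=H_0\psi+W\psi$ and introduce
\begin{gather*}
 W=\Pi(H(A)+\Phi(\psi)-H_0),\qquad S=\partial_tH(A)=qM_1(E)-2q^2M_2(A,E),\\
 \Lambda=1+\max_{0\le t\le T}\|\psi(t)\|_2\ge2 .
\end{gather*}
Our aim is a bound for $\Lambda$. The next lemma shows what the Maxwell part provides.

\begin{lem}\label{LemField}
Let $v,w\in\cH^2$. On $[-1,T+1]$ we have
\begin{gather}
 \|Wv\|_0\le C\|v\|_*,\qquad C^{-1}\|\psi\|_2\le1+\|\partial_t\psi\|_0\le C\|\psi\|_2,\label{W0}\\
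 |\langle Sv,w\rangle|\le C\mathfrak b(v,w),\qquad|\langle(\partial_tS)v,w\rangle|\le C\big(\|v\|_*\|w\|_2+\|v\|_2\|w\|_*\big).\label{S12}
\end{gather}
On $[0,T]$ we further have
\begin{equation}\label{W1}
 \|E\|_{H^1}+\|\cC A\|_\eps\le C\Lambda^{3/2},\qquad\|Sv\|_0+\|(\partial_tW)v\|_0\le C\Lambda^{3/2}\|v\|_* .
\end{equation}
\end{lem}

\begin{proof}
I) The bound for $W$ follows from~\eqref{V}, \eqref{P1}, \eqref{P5}, and~\eqref{EnBd}. It gives $\|W\psi\|_0\le C\|\psi\|_2^{1/2}$, and hence the second part of~\eqref{W0}.

II) Put $h=q\,j(v,w)-2q^2\rho(v,w)A\in H^1_0(G)^3$. Then
\[
 \langle Sv,w\rangle=\int_GE\cdot h\,dx,\qquad\langle(\partial_tS)v,w\rangle=\int_G\big(\partial_tE\cdot h+2q^2|E|^2\rho(v,w)\big)\,dx .
\]
Since $\|h\|_{L^2}\le C\mathfrak b(v,w)$, the first part of~\eqref{S12} holds. From~\eqref{P3} we infer $\|J\|_{L^{3/2}}\le C$. As $Q$ is a contraction on $\cV$, equation~\eqref{Gal} yields
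\[
 |(\partial_tE,a)_\eps|\le|(\mu^{-1}B,\curl a)|+\|J\|_{L^{3/2}}\|Qa\|_{L^3}\le C\|a\|_\cV\qquad\text{for } a\in\cV.
\]
We insert the real and imaginary parts of $\PP\eps^{-1}h$ and use~\eqref{Proj} to get $|\int\partial_tE\cdot h\,dx|\le C\|h\|_{H^1}$. We also have
\[
 \|h\|_{H^1}+\|\rho(v,w)\|_{L^\infty}\le C\big(\|j(v,w)\|_{H^1}+\|\rho(v,w)\|_{H^2}\big).
\]
The second part of~\eqref{S12} thus follows from~\eqref{P4}.

III) Taking $v=w=\psi$, we see that $J\in H^1_0(G)^3$ and $\|J\|_{H^1}\le C\|\psi\|_2^{3/2}$. By~\eqref{Gal} and~\eqref{Proj},
\[
 \frac{d}{dt}\Big(\|\cC A\|_\eps^2+(\mu^{-1}\curl E,\curl E)\Big)=-2\big(\mu^{-1}\curl E,\curl(\eps^{-1}J)\big).
\]
At $t=0$ the bracket is bounded because of~\eqref{Gal}, \eqref{GalData}, and~\eqref{W0}. Hence $\|\cC A\|_\eps+\|\curl E\|_{L^2}\le C\Lambda^{3/2}$ on $[0,T]$. Since $\div(\eps E)=0$ and $E\times\nu=0$, Lemma~\ref{LemDivCurl} bounds all first derivatives of $E$. The last claim follows from~\eqref{P1} and $\partial_tW=\Pi(S+\partial_t\Phi)$, where
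\begin{equation}\label{Phit}
 \|\partial_t\Phi(\psi)\|_{L^\infty}\le C\|\partial_t\psi\|_0
\end{equation}
by~\eqref{P5}.
\end{proof}

We next decompose functions $u\in L^2(\R,\cH^0)$ with respect to the time frequency $\tau$, where $i\partial_t$ corresponds to the multiplication by $\tau$. The letters $\lambda,\lambda'$ denote numbers in $\{1,2,4,\dots\}$. Let $u_1$ be the part of $u$ with $|\tau|<2$, and for $\lambda\ge2$ let $u_\lambda$ be the part with $\lambda\le|\tau|<2\lambda$. The symbols $u_{<\lambda}$ and $u_{\ge\lambda}$ denote the corresponding sums. We write $\|\cdot\|$ for the norm of $L^2(\R,\cH^0)$ and $\|u\|_{(*)}^2=\int_\R\|u(t)\|_*^2\,dt$, and we set
\[
 c_\lambda=\lambda\|u_\lambda\|+\|u_\lambda\|_{L^2(\R,\cH^2)},\qquad\cN(u)^2=\sum_\lambda c_\lambda^2 .
\]
By Plancherel's theorem, $\cN(u)$ is equivalent to $\|u\|_{H^1(\R,\cH^0)}+\|u\|_{L^2(\R,\cH^2)}$. H\"older's inequality gives
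\begin{equation}\label{Star}
 \|u_\lambda\|_{(*)}\le\lambda^{-1/4}c_\lambda,\quad\|\partial_tu_\lambda\|_{(*)}\le2\lambda^{3/4}c_\lambda,\quad\|u_{\ge\lambda}\|_{(*)}\le\lambda^{-1/4}\cN(u).
\end{equation}

The following estimate is the core of the paper. It only involves the bounds~\eqref{S12}, which are controlled by the energy.

\begin{prop}\label{PropTime}
Let $\mathfrak s(t)$, $t\in\R$, be a $C^1$-family of bounded Hermitian forms on $\cH^2$ with
\[
 |\mathfrak s(t)(v,w)|\le\mathfrak b(v,w),\qquad|\mathfrak s'(t)(v,w)|\le\|v\|_*\|w\|_2+\|v\|_2\|w\|_* .
\]
Let $u\in H^1(\R,\cH^2)$ and $F=(i\partial_t-H_0)u$. Then
\[
 \Big|\int_\R\mathfrak s(u,\partial_tu)\,dt\Big|\le C\big(\cN(u)^2+\|F\|^2_{H^{1/4}(\R,\cH^0)}\big).
\]
\end{prop}

\begin{proof}
By approximation we may assume that only finitely many $u_\lambda$ are nonzero. We have to sum the numbers $I_{\lambda\lambda'}=\int\mathfrak s(u_\lambda,\partial_tu_{\lambda'})\,dt$.

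Fix a Schwartz function $k$ with integral one whose Fourier transform is supported in $[-1,1]$. For $\omega>0$ let $\mathfrak s_\omega$ be the convolution of $\mathfrak s$ with $\omega k(\omega\,\cdot)$. We then have
\begin{equation}\label{Moll}
\begin{gathered}
 |\mathfrak s_\omega(v,w)|\le C\mathfrak b(v,w),\\
 |(\mathfrak s-\mathfrak s_\omega)(v,w)|\le C\omega^{-1}\big(\|v\|_*\|w\|_2+\|v\|_2\|w\|_*\big).
\end{gathered}
\end{equation}
Moreover, $\int\mathfrak s_\omega(v,w)\,dt=0$ for $v,w\in L^2(\R,\cH^2)$ whose time frequency supports have distance larger than $\omega$.

I) Let $\lambda\ge4\lambda'$. The frequency supports have distance at least $\lambda/2$, so that we can replace $\mathfrak s$ by $\mathfrak s-\mathfrak s_{\lambda/4}$. Estimate~\eqref{Moll} yields
\[
 |I_{\lambda\lambda'}|\le C\lambda^{-1}\|u_\lambda\|_{L^2(\R,\cH^2)}\|\partial_tu_{\lambda'}\|_{L^2(\R,\cH^2)}\le C\frac{\lambda'}{\lambda}c_\lambda c_{\lambda'} .
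\]
By Schur's test, the sum of these absolute values is at most $C\cN(u)^2$.

II) Let $\lambda'\ge4\lambda$. Since $\mathfrak s$ is Hermitian, an integration by parts gives
\[
 I_{\lambda\lambda'}=-\overline{I_{\lambda'\lambda}}-\int\mathfrak s'(u_\lambda,u_{\lambda'})\,dt .
\]
The first terms were summed in step~I). In the second ones we first sum over $\lambda'$ and then use~\eqref{Star}, obtaining
\[
 \sum_\lambda\Big|\int\mathfrak s'(u_\lambda,u_{\ge4\lambda})\,dt\Big|\le C\sum_\lambda\lambda^{-1/4}c_\lambda\,\cN(u)\le C\cN(u)^2 .
\]

III) Let $\lambda/2\le\lambda'\le2\lambda$ and choose $\omega=(2\lambda)^{3/4}$. From~\eqref{Star} and~\eqref{Moll} we deduce
\[
 \Big|\int(\mathfrak s-\mathfrak s_\omega)(u_\lambda,\partial_tu_{\lambda'})\,dt\Big|\le C\omega^{-1}\lambda^{3/4}c_\lambda c_{\lambda'}\le Cc_\lambda c_{\lambda'} .
\]
To treat $\mathfrak s_\omega$, let $P_l$ be the projection onto the time frequencies in $[l\omega,(l+1)\omega)$ for $l\in\mathbb Z$. Put $v_l=P_lu_\lambda$ and $w_m=P_m\partial_tu_{\lambda'}$. The integral of $\mathfrak s_\omega(v_l,w_m)$ vanishes unless $|l-m|\le2$ and $v_l\ne0$. In this case $l\omega\le2\lambda=\omega^{4/3}$, and the equation $H_0u=i\partial_tu-F$ implies
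\begin{align*}
 \|(H_0-l\omega)v_l\|&\le\omega\|v_l\|+\|P_lF_\lambda\|,\\
 \|(H_0-l\omega)w_m\|&\le3\omega\|w_m\|+2\lambda'\|P_mF_{\lambda'}\| .
\end{align*}
We apply~\eqref{Moll} and Corollary~\ref{CorBil} with $\tau=l\omega$ at each time. The Cauchy--Schwarz inequality in $t$ and $l$ then leads to
\begin{align*}
 \Big|\int\mathfrak s_\omega(u_\lambda,\partial_tu_{\lambda'})\,dt\Big|
 &\le C\lambda\big(\|u_\lambda\|+\omega^{-1}\|F_\lambda\|\big)\,\lambda'\big(\|u_{\lambda'}\|+\omega^{-1}\|F_{\lambda'}\|\big)\\
 &\le C\big(c_\lambda+\lambda^{1/4}\|F_\lambda\|\big)\big(c_{\lambda'}+(\lambda')^{1/4}\|F_{\lambda'}\|\big).
\end{align*}
Summation over $\lambda$ and $\lambda'$ completes the proof.
\end{proof}

We now apply this result to the wave function. The large bounds~\eqref{W1} will only enter terms which grow slower than $\Lambda^2$.

\begin{prop}\label{PropH2}
We have $\Lambda\le C(r,T)$.
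\end{prop}

\begin{proof}
I) We differentiate the first equation in~\eqref{Gal}. Since $H_0+W$ is symmetric on $\Pi\cH^0$, it follows that
\[
 \frac{d}{dt}\|\partial_t\psi\|_0^2=2\Im\langle(S+\partial_t\Phi)\psi,\partial_t\psi\rangle .
\]
Fix $t\in[0,T]$ and put $\delta=\Lambda^{-9/8}$. If $t>2\delta$, take $\chi\in C_c^\infty((0,t))$ with $0\le\chi\le1$, $\chi=1$ on $[\delta,t-\delta]$, $|\chi'|\le C\delta^{-1}$, and $|\chi''|\le C\delta^{-2}$. Otherwise let $\chi=0$. Set $u=\chi\psi$. As $\langle S\psi,\psi\rangle$ is real, we have $\Im\langle Su,\partial_tu\rangle=\chi^2\Im\langle S\psi,\partial_t\psi\rangle$.

Estimates~\eqref{EnBd}, \eqref{W0}, and~\eqref{W1} give $|\langle S\psi,\partial_t\psi\rangle|\le C\Lambda^3$ on $[0,T]$. The part of $[0,t]$ where $\chi\ne1$ hence contributes at most $C\delta\Lambda^3=C\Lambda^{15/8}$. Using also~\eqref{W0} and~\eqref{Phit}, we arrive at
\begin{equation}\label{Gr1}
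 \|\psi(t)\|_2^2\le C\Lambda^{15/8}+C\int_0^t\|\psi\|_2^2\,ds+C\Big|\int_\R\langle Su,\partial_tu\rangle\,ds\Big| .
\end{equation}
In the last integral we may multiply $S$ by a fixed function in $C_c^\infty((-1,T+1))$ which equals one on $[0,T]$. By~\eqref{S12} and~\eqref{P4}, a fixed multiple of the resulting form satisfies the assumptions of Proposition~\ref{PropTime}. We further have
\begin{equation}\label{Gr2}
 \cN(u)^2\le C\int_0^t\|\psi\|_2^2\,ds+C\delta^{-1},\qquad F=(i\partial_t-H_0)u=i\chi'\psi+Wu .
\end{equation}

II) We estimate $F$ in $H^{1/4}(\R,\cH^0)$. Since $\Lambda\le\delta^{-1}$, we have $\|\chi'\psi\|\le C\delta^{-1/2}$ and $\|\partial_t(\chi'\psi)\|\le C\delta^{-3/2}$. Interpolation yields
\[
 \|\chi'\psi\|^2_{H^{1/4}(\R,\cH^0)}\le C\delta^{-3/2}=C\Lambda^{27/16}.
\]
For the second summand we replace $W$ outside of $[0,T]$ by the constant operators $W(0)$ and $W(T)$. This does not change $Wu$, and the bounds for $W$ and $\partial_tW$ in~\eqref{W0} and~\eqref{W1} then hold on $\R$. Plancherel's theorem and~\eqref{EnBd} show that $\|u\|_{(*)}$ and $\|u_{<\lambda}\|_{(*)}$ are bounded by
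\[
 \|u\|_{L^2(\R,\cH^1)}^{1/2}\|u\|_{L^2(\R,\cH^2)}^{1/2}\le C\Lambda^{1/2}.
\]
The low frequencies thus satisfy
\[
 \sum_{\lambda\le\Lambda^{3/2}}\lambda^{1/2}\|(Wu)_\lambda\|^2\le\Lambda^{3/4}\|Wu\|^2\le C\Lambda^{7/4}.
\]
For $\lambda>\Lambda^{3/2}$ we split $u=u_{\ge\lambda}+u_{<\lambda}$ and use~\eqref{Star} to compute
\begin{align*}
 \lambda^{1/4}\|(Wu)_\lambda\|&\le\lambda^{1/4}\|Wu_{\ge\lambda}\|+\lambda^{-3/4}\big(\|W\partial_tu_{<\lambda}\|+\|(\partial_tW)u_{<\lambda}\|\big)\\
 &\le C\sum_{\lambda'\ge\lambda}\Big(\frac{\lambda}{\lambda'}\Big)^{1/4}c_{\lambda'}+C\sum_{\lambda'<\lambda}\Big(\frac{\lambda'}{\lambda}\Big)^{3/4}c_{\lambda'}+C\lambda^{-3/4}\Lambda^2 .
\end{align*}
By Schur's test, the sum of the squares over these $\lambda$ is at most $C\cN(u)^2+C\Lambda^{-9/4}\Lambda^4$. Altogether,
\begin{equation}\label{Gr3}
 \|F\|^2_{H^{1/4}(\R,\cH^0)}\le C\cN(u)^2+C\Lambda^{7/4}.
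\end{equation}

III) Proposition~\ref{PropTime} and the inequalities \eqref{Gr1} to \eqref{Gr3} imply
\[
 \|\psi(t)\|_2^2\le C\Lambda^{15/8}+C\int_0^t\|\psi\|_2^2\,ds\qquad\text{for all } t\in[0,T].
\]
Gronwall's inequality gives $\Lambda^2\le C\Lambda^{15/8}$. Since $\Lambda$ is finite for the truncated system, the assertion follows.
\end{proof}

With this bound at hand, the estimate at the next level is linear.

\begin{theorem}\label{ThmApriori}
Every solution of~\eqref{Gal} with~\eqref{GalData} satisfies
\[
 \|z(t)\|_X+\|\partial_tz(t)\|_X+\|\psi(t)\|_2+\|\cC A(t)\|_\eps\le C(r,T)
\]
for $t\in[0,T]$, uniformly in $R$.
\end{theorem}

\begin{proof}
By Proposition~\ref{PropH2} and Lemma~\ref{LemField}, it remains to bound $\partial_tz$. These results also show that $\|\partial_t\psi\|_0+\|\partial_tA\|_\cV\le C$. Differentiating~\eqref{Ham}, we obtain $\Omega(\partial_t^2z,\eta)=\cE''(z)(\partial_tz,\eta)$ for $\eta\in X_R$. The choice $\eta=\partial_t^2z$ gives $\cE''(z)(\partial_tz,\partial_t^2z)=0$. Due to~\eqref{E2} and~\eqref{E3}, the function $Y=\cE''(z)(\partial_tz,\partial_tz)$ therefore satisfies
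\[
 \|\partial_tz\|_X^2\le2Y+C,\qquad Y'=\cE'''(z)(\partial_tz,\partial_tz,\partial_tz)\le C\|\partial_tz\|_X^2 .
\]
As $Y(0)\le C$, Gronwall's inequality concludes the proof.
\end{proof}

\section{Existence and uniqueness of solutions}\label{Sec4}

One stability estimate gives both uniqueness and the convergence of the truncated solutions. It relies on the relative energy method of Dafermos~\cite{Da}.

\begin{lem}\label{LemStab}
Let $K>0$ and $\vartheta\ge0$. Take $z,\tilde z\in W^{1,\infty}((0,T),X)$ with norms at most $K$. Assume that
\begin{equation}\label{Approx}
 |\cE'(z)\eta-\Omega(\partial_tz,\eta)|\le\vartheta\|\eta\|_X
\end{equation}
for almost all $t$ and all $\eta\in X$, and the same for $\tilde z$. Then $\zeta=z-\tilde z$ satisfies
\[
 \|\zeta(t)\|_X^2\le C(K,T)\big(\|\zeta(0)\|_X^2+\vartheta\big)\qquad\text{for } t\in[0,T].
\]
\end{lem}

\begin{proof}
Put $D=\cE(z)-\cE(\tilde z)-\cE'(\tilde z)\zeta$. Taylor's formula and~\eqref{E2} yield
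\[
 \tfrac14\|\zeta\|_X^2-C|\zeta|^2\le D\le C\|\zeta\|_X^2 .
\]
The function $D$ is Lipschitz, and the chain rule gives
\[
 D'=\big(\cE'(z)-\cE'(\tilde z)\big)\partial_t\zeta+\big(\cE'(z)-\cE'(\tilde z)-\cE''(\tilde z)\zeta\big)\partial_t\tilde z .
\]
By~\eqref{Approx}, the first summand differs from $\Omega(\partial_t\zeta,\partial_t\zeta)=0$ by at most $C\vartheta$. The second one is bounded by $C\|\zeta\|_X^2$ since $\cE$ is a continuous polynomial. With $\eta=(i\zeta_1,0,-2\zeta_2)$ we further have
\[
 \frac{d}{dt}|\zeta|^2=\Omega(\partial_t\zeta,\eta)\le\big(\cE'(z)-\cE'(\tilde z)\big)\eta+C\vartheta\le C\|\zeta\|_X^2+C\vartheta .
\]
We now apply Gronwall's inequality to $D+C_1|\zeta|^2$ with a sufficiently large $C_1$.
\end{proof}

The projections $\Pi\psi_0$ need not satisfy~\eqref{GalData} uniformly in $R$, because $V$ may be singular. As in Section~4 of~\cite{Sp}, the initial value has to be adapted to the approximating problem.

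\begin{lem}\label{LemData}
Let $z_0=(\psi_0,A_0,E_0)$ be as in Theorem~\ref{Main}. For all large $R$ there is $z_{0,R}\in X_R$ such that $z_{0,R}\to z_0$ in $X$ as $R\to\infty$ and the solution of~\eqref{Gal} starting at $z_{0,R}$ satisfies~\eqref{GalData} with a constant $C(r)$ in place of $r$.
\end{lem}

\begin{proof}
Set $A_R=QA_0$ and $E_R=QE_0$. These fields converge in $\cV$ to $A_0$ and $E_0$, and $\|A_R\|_\cV+\|\cC A_R\|_\eps+\|E_R\|_\cV\le r$. By~\eqref{E1} there is $c=c(r)$ with $H(A_R)+c\ge\frac12H_0$ in the form sense. Let $f=(H(A_0)+c)\psi_0\in\cH^1$. The Lax--Milgram lemma provides $v_R\in\Pi\cH^0$ with $\Pi(H(A_R)+c)v_R=\Pi f$. The function
\[
 \Pi(H(A_R)+c)(v_R-\Pi\psi_0)=\Pi\big((H(A_0)+c)\psi_0-(H(A_R)+c)\Pi\psi_0\big)
\]
tends to zero in the dual of $\cH^1$, and hence $v_R\to\psi_0$ in $\cH^1$.

For large $R$ we define $\psi_R=v_R/\|v_R\|_0$ and $z_{0,R}=(\psi_R,A_R,E_R)$. Then $\Pi H(A_R)\psi_R=(\Pi f-cv_R)/\|v_R\|_0$ is bounded in $\cH^1$ by $C(r)$. As in~\eqref{W0}, we deduce $\|\psi_R\|_2\le C(r)$. Estimates~\eqref{P4} and~\eqref{P5} now bound the initial current in $L^2$ and $\Phi(\psi_R)\psi_R$ in $\cH^1$. So the right-hand sides of~\eqref{Gal} at $t=0$ are bounded in $X$ by $C(r)$.
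\end{proof}

\textbf{Proof of Theorem~\ref{Main}:} Let $z_R=(\psi,A,E)$ be the solution of~\eqref{Gal} with the initial value from Lemma~\ref{LemData}, and fix $T>0$. Theorem~\ref{ThmApriori} bounds $z_R$ in $W^{1,\infty}((0,T),X)$. The projections $\Pi$ and $Q$ commute with $H_0$ and $\cC$, respectively. For $\eta\in X$ we therefore have
\begin{align*}
 \cE'(z_R)\eta-\Omega(\partial_tz_R,\eta)
 ={}&2\Re\langle(H(A)+\Phi(\psi)-H_0)\psi,(1-\Pi)\eta_1\rangle\\
 &-(J,(1-Q)\eta_2).
\end{align*}
By Theorem~\ref{ThmApriori} and Lemma~\ref{LemProd}, the first factors on the right are bounded in $L^2$. The second factors have $L^2$-norm at most $CR^{-1/2}\|\eta\|_X$. So $z_R$ satisfies~\eqref{Approx} with $\vartheta=CR^{-1/2}$.

Lemmas~\ref{LemStab} and~\ref{LemData} show that $z_R$ converges in $C([0,T],X)$ as $R\to\infty$ to a function $z$ with $z(0)=z_0$. The derivatives $\partial_tz_R$ converge weakly$^*$ in $L^\infty((0,T),X)$, and hence $z$ solves~\eqref{Ham}. The limit inherits the conservation laws and, by lower semicontinuity, the bounds of Theorem~\ref{ThmApriori}.

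In particular, $A$ and $E=-\partial_tA$ are bounded in $\cV\subseteq H^1(G)^3$, and $\curl(\mu^{-1}B)=\eps\cC A$ is bounded in $L^2$. Since $\div B=0$ and $B\cdot\nu=0$, Lemma~\ref{LemDivCurl} with $\beta=\mu$ and $a=\mu^{-1}B$ bounds $B$ in $H^1$.

Finally, Lemma~\ref{LemStab} with $\vartheta=0$ yields uniqueness in $W^{1,\infty}((0,T),X)$ and the Lipschitz dependence on the data. As $T$ was arbitrary, the solution is global. \hfill$\qed$

\end{document}
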